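\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Bil}{Bil}
\newcommand{\oD}{\operatorname{D}}
\newcommand{\oF}{\operatorname{F}}
\newcommand{\oS}{\operatorname{S}}
\newcommand{\oM}{\operatorname{M}}
\newcommand{\FF}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}

\begin{document}

\title{Uniqueness of Rankin--Selberg models: the modular case}
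\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-archimedean local field with residue field $\FF_q$, and let
$\ell\nmid q$ be a prime. We prove that the multiplicity one theorem for
$\GL_n(F)\times\GL_m(F)$, $n\geq m$, holds for $\ell$-modular representations
if and only if $\ell$ does not divide the order of $\GL_m(\FF_q)$. For every
$\ell$, we compute the multiplicities of all generic representations.
\end{abstract}

\maketitle

\section{Introduction and the main results}

The multiplicity one theorem for general linear groups underlies the theory of
Rankin--Selberg periods and the Gan--Gross--Prasad restriction problem
(\cite{JPSS,GGP}). For complex representations it is known over every local
field. The two basic cases over $p$-adic fields are due to
Aizenbud--Gourevitch--Rallis--Schiffmann \cite{AGRS} and Sun \cite{Sun}. See
\cite{GGP,CS} for higher corank, \cite{AAG,Me} for function fields, and
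\cite{SZ,JSZ,LS} for archimedean fields.

Much less is known when the coefficient field has characteristic $\ell>0$.
S\'echerre and Venketasubramanian \cite{SV} classify the irreducible
representations of $\GL_n$ with a $\GL_{n-1}$-invariant functional when the
residue cardinality $q$ is not $1$ modulo $\ell$, and find examples of
multiplicity two when it is. Kurinczuk and Matringe \cite{KM} construct the
modular Rankin--Selberg factors, for which uniqueness after a general twist
suffices. The proof in \cite{AGRS} compares degrees of homogeneity of
distributions, and these are now defined only modulo the order of $q$. As far
as we know, it has been an open problem to decide for which $\ell$ the
multiplicity one theorem is true. We solve it in this article.

Let $F$ be a non-archimedean local field, of any characteristic, with residue
field $\FF_q$. Let $\ell\nmid q$ be a prime. All representations are smooth,
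with coefficients in $R:=\overline{\FF}_\ell$. Put $G_n:=\GL_n(F)$. For
representations $\pi$ of $G_n$ and $\sigma$ of $G_m$, let $\mu(\pi,\sigma)$ be
the dimension of the space of Rankin--Selberg functionals on
$\pi\otimes\sigma$.

\begin{introtheorem}\label{A}
Let $n\geq m\geq0$. The inequality
\[
  \mu(\pi,\sigma)\leq1
\]
holds for all irreducible representations $\pi$ of $G_n$ and $\sigma$ of $G_m$
if and only if $\ell$ does not divide the order of $\GL_m(\FF_q)$.
\end{introtheorem}

The functionals are defined in Section \ref{sec:models}. In the \emph{basic
case} $n=m+1$ one has
\[
  \mu(\pi,\sigma)=\dim\Hom_{G_m}(\pi\otimes\sigma,R).
\]
The cases $n=m$ and $m=0$ give the Fourier--Jacobi model of equal rank and the
Whittaker model. Note that the condition in Theorem \ref{A} does not involve
$n$, so that $\ell$ need not be banal for $G_n$.

Each direction of Theorem \ref{A} comes from a more precise statement. Put
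$\nu:=|\det|$ and $\pi^\dagger:=\nu^{-1/2}\pi^\vee$. For irreducible $\pi$, let
$\supp\pi$ be the set of representations which occur in its supercuspidal
support. We say that $\pi$ and $\sigma$ \emph{have a common cycle} if there is
a supercuspidal $\rho$ such that
\[
  \nu^i\rho\in\supp\pi\quad\text{and}\quad(\nu^i\rho)^\dagger\in\supp\sigma
  \qquad\text{for all }i\in\mathbb Z.
\]

\begin{introtheorem}\label{B}
If $\pi$ and $\sigma$ are irreducible and have no common cycle, then
$\mu(\pi,\sigma)\leq1$.
\end{introtheorem}

For the next result, let $a_\rho(\pi)$ be the multiplicity of a cuspidal
representation $\rho$ in the cuspidal (rather than supercuspidal) support of
$\pi$.

\begin{introtheorem}\label{C}
If $\pi$ and $\sigma$ are irreducible and generic, then
\[
  \mu(\pi,\sigma)=\prod_{\rho}
  \bigl(1+\min\{a_\rho(\pi),\,a_{\rho^\dagger}(\sigma)\}\bigr),
\]
where $\rho$ runs over the irreducible cuspidal representations of all $G_d$,
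$d\geq1$, such that $\nu\rho\cong\rho$.
\end{introtheorem}

Let $e$ be the order of $q$ in $R^\times$. It follows that the largest
multiplicity of a generic pair is exactly $2^{\lfloor m/e\rfloor}$. In
particular, the multiplicities for $(G_{m+1},G_m)$ are unbounded as $m$ grows,
for every $F$ and every $\ell$. When $e=1$, we also express the multiplicities
of all irreducible representations through Bernstein--Zelevinsky derivatives.

\begin{introtheorem}\label{D}
Assume that $q\equiv1\pmod\ell$. For all irreducible $\pi$ of $G_n$ and
$\sigma$ of $G_m$, with $n\geq m$,
\[
  \mu(\pi,\sigma)=\sum_{k=0}^m
  \dim\Hom_{G_k}\bigl(\pi^{(n-k)},(\sigma^{(m-k)})^\dagger\bigr).
\]
\end{introtheorem}

We do not know whether $2^{\lfloor m/e\rfloor}$ also bounds the multiplicities
of non-generic pairs when $m\geq e$, and we do not treat other classical
groups.

Our starting point is the reduction to the basic case used by Liu and Sun
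\cite{LS}, which follows \cite{JSZ,GGP}. One induces the given representation
together with a general twist of an auxiliary generic representation. The
result is irreducible, and an integral over an open orbit turns functionals for
the given representation into functionals for the induced one. Modulo $\ell$
there is no theorem to quote in the basic case. But the basic case is visibly
invariant under $g\mapsto{}^tg^{-1}$, and the reduction carries this symmetry
to every corank. We then use the same open orbit in both directions.
Restricting to it lowers the rank and gives upper bounds. Extending from it,
with the twist treated as an indeterminate, gives lower bounds.

Over $\mathbb C$, descents of this kind were carried out for standard modules
by M{\oe}glin--Waldspurger \cite{MW} and by Chan \cite{Ch}, whose argument is
the closest to our proof of Theorem \ref{B}. They depend on ordering real
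exponents, which is impossible on a cycle. Lemma \ref{extract} takes the place
of the Langlands classification. The study of bilinear forms through
derivatives goes back to \cite{BZ,JPSS,CPS}. The cancellation behind Theorem
\ref{D} is of the type familiar from Smith theory (see \cite{TV}).

\section{Rankin--Selberg models}\label{sec:models}

Fix a square root of $q$ in $R$, a nontrivial character $\psi\colon F\to
R^\times$, and a uniformizer $\varpi$ of $F$. A representation of $G_n$ is said
to have \emph{degree} $n$. The group $G_0$ is trivial. We write $\pi^\vee$ for
the smooth contragredient of $\pi$, and $\pi^\theta$ for the twist of $\pi$ by
$g\mapsto{}^tg^{-1}$. On irreducible representations, $\dagger$ and $\theta$
are involutions, and
\begin{equation}\label{thetadagger}
  (\pi^\theta)^\dagger\cong(\nu\pi^\dagger)^\theta .
\end{equation}

Let $\pi$ and $\sigma$ have degrees $n$ and $m$. Suppose first that $n>m$.
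Embed $G_m$ in the upper left corner of $G_n$, and let $U_{n,m}$ be the
unipotent radical of the standard parabolic subgroup of type $(m+1,1,\dots,1)$.
Define a character of $G_m\ltimes U_{n,m}$ by
\[
  \psi_{n,m}(gu):=\nu(g)^{(n-m-1)/2}\,\psi(u_{m+1,m+2}+\dots+u_{n-1,n}),
\]
and put
\[
  \oM(\pi,\sigma):=\Hom_{G_m\ltimes U_{n,m}}(\pi\otimes\sigma,\psi_{n,m}),
\]
where $U_{n,m}$ acts trivially on $\sigma$. If $n=m$, put
\[
  \oM(\pi,\sigma):=\Hom_{G_n}(\pi\otimes\sigma\otimes\omega_n,R),
\]
where $\omega_n$ is the Weil representation on $C_c^\infty(F^n)$, given by
$(gf)(v)=\nu(g)^{-1/2}f(g^{-1}v)$. If $n<m$, put
$\oM(\pi,\sigma):=\oM(\sigma,\pi)$. These are the equivariance properties of
the integrals of \cite{JPSS} at $s=\frac12$. In all cases we set
\[
  \mu(\pi,\sigma):=\dim\oM(\pi,\sigma)=\mu(\sigma,\pi).
\]

\section{Preliminaries}

\subsection{Supports}

We write $\times$ for normalized parabolic induction and $r_{a,b}$ for the
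normalized Jacquet functor to $G_a\times G_b$. Both are exact and preserve
finite length. Cuspidal representations are understood to be irreducible and of
positive degree. The \emph{line} of a cuspidal $\rho$ is the finite set
$\{\nu^i\rho\mid i\in\mathbb Z\}$. If it has $o$ elements, then comparing the
central characters of $\rho$ and $\nu^o\rho$ shows that
\begin{equation}\label{divide}
  e\ \text{ divides }\ o\cdot\deg\rho .
\end{equation}
A \emph{cycle} is the line of a supercuspidal representation. We use the
following known facts.

\begin{itemize}
\item[(P1)] An irreducible representation has a well-defined cuspidal support
and a well-defined supercuspidal support. If $\alpha,\beta$ are irreducible,
then every irreducible subquotient $\pi$ of $\alpha\times\beta$ has
$\supp\pi=\supp\alpha\cup\supp\beta$. The same equality holds if $\pi$ is
irreducible and $\alpha\otimes\beta$ is a subquotient of $r_{a,b}(\pi)$. In
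that case $\beta^\vee\otimes\alpha^\vee$ is a subquotient of
$r_{b,a}(\pi^\vee)$. See \cite[Chapter II]{V1} and \cite{V2,MS}.

\item[(P2)] Irreducible representations of $G_n$ with different supercuspidal
supports have no nonsplit extension (\cite{EH,DS}).

\item[(P3)] If $\alpha,\beta$ are irreducible and no line meets both of their
cuspidal supports, then $\alpha\times\beta$ is irreducible and isomorphic to
$\beta\times\alpha$ (\cite[Sections 2 and 5]{MS}). Its cuspidal support is then
the sum of those of $\alpha$ and $\beta$.
\end{itemize}

\subsection{Mirabolic groups}

We recall the theory of \cite[Sections 3 and 4]{BZ}. It uses only invariant
measures and Fourier analysis on unions of pro-$p$ groups, where $p$ is the
residue characteristic, and is valid over $R$ (see \cite[III.1]{V1}).

Let $P_N=G_{N-1}\ltimes V_N\subset G_N$ be the group of matrices with last row
$(0,\dots,0,1)$. View $\psi$ as the character $v\mapsto\psi(v_{N-1,N})$ of
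$V_N$. With $\ind$ denoting unnormalized compact induction, there are exact
functors
\begin{align*}
  \Psi^-A&:=\nu^{-1/2}A_{V_N}, & \Psi^+\alpha&:=\nu^{1/2}\alpha,\\
  \Phi^-A&:=\nu^{-1/2}A_{V_N,\psi}, &
  \Phi^+B&:=\ind_{P_{N-1}V_N}^{P_N}(\nu^{1/2}B\otimes\psi),
\end{align*}
where $A$, $\alpha$, $B$ are representations of $P_N$, $G_{N-1}$, $P_{N-1}$.
Terms involving $P_0$ are understood to be zero. One has
$\Phi^-\Phi^+\cong\mathrm{id}$, and an exact sequence
\begin{equation}\label{bz}
  0\to\Phi^+\Phi^-A\to A\to\Psi^+\Psi^-A\to0 .
\end{equation}

For $0\leq k<N$ and $\alpha$ of degree $k$, put
\[
  \oD_kA:=\Psi^-(\Phi^-)^{N-1-k}A,\qquad
  \oS_N(\alpha):=(\Phi^+)^{N-1-k}\Psi^+\alpha .
\]
Then $\oD_j\oS_N(\alpha)$ is $\alpha$ for $j=k$ and is zero otherwise, and
$\oS_N(\alpha)$ is irreducible if $\alpha$ is. Iterating \eqref{bz} gives a
filtration by exact functors
\[
  0=\oF_{-1}A\subset\oF_0A\subset\dots\subset\oF_{N-1}A=A,\qquad
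  \oF_kA/\oF_{k-1}A\cong\oS_N(\oD_kA).
\]
We call $A$ \emph{finite} if every $\oD_kA$ has finite length. Let
$\Gamma_N:=\oS_N(R)$, where $R$ has degree $0$. This is the Gelfand--Graev
representation of $P_N$.

For $\pi$ of degree $n$, put $\oD_k\pi:=\oD_k(\pi|_{P_n})$ if $k<n$,
$\oD_n\pi:=\pi$, and $\oD_k\pi:=0$ if $k>n$. Thus $\oD_k\pi$ is the derivative
$\pi^{(n-k)}$, indexed by its degree. It is obtained from $r_{k,n-k}(\pi)$ by
taking Whittaker coinvariants in the second factor. If $\pi$ is irreducible,
then $\dim\oD_0\pi\leq1$, and $\pi$ is called \emph{generic} when equality
holds. Cuspidal representations are generic. In particular, derivatives
preserve finite length.

Let $A$ be a representation of $P_a$, and let $\pi$ have degree $b$. There are
two products, both representations of $P_{a+b}$. The product $A\times\pi$ is
compactly induced from
\[
  \begin{pmatrix}g&*&v\\0&h&0\\0&0&1\end{pmatrix}\mapsto
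  \nu(g)^{b/2}\nu(h)^{-a/2}\,
  A\begin{pmatrix}g&v\\0&1\end{pmatrix}\otimes\pi(h),
  \qquad g\in G_{a-1},\ h\in G_b,
\]
and $\pi\times A$ is induced from
\begin{equation}\label{closed}
  \begin{pmatrix}h&*\\0&y\end{pmatrix}\mapsto
  \nu(h)^{a/2}\nu(y)^{-b/2}\,\pi(h)\otimes A(y),\qquad h\in G_b,\ y\in P_a.
\end{equation}
Induction in stages gives $(A\times\tau)\times\pi\cong A\times(\tau\times\pi)$.
By \cite[4.13]{BZ}, the functors $\Psi^-$ and $\Phi^-$ commute with
$\pi\times(\,\cdot\,)$, one has $\Psi^-(A\times\pi)\cong\Psi^-A\times\pi$, and
there is an exact sequence
\begin{equation}\label{twoorbits}
  0\to\Phi^-A\times\pi\to\Phi^-(A\times\pi)\to\Psi^-A\times(\pi|_{P_b})\to0 .
\end{equation}
Consequently $\oD_k(\pi\times A)\cong\pi\times\oD_{k-b}A$, which is zero for
$k<b$. One also gets the \emph{Leibniz rule}: $\oD_k(A\times\pi)$ has a
filtration with quotients $\oD_iA\times\oD_{k-i}\pi$. The same rule holds for a
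product of two representations of general linear groups.

For $\pi$ of degree $n$ and $N>n$, put
\[
  \pi^{[N]}:=\Gamma_{N-n}\times\pi .
\]
Then $\oD_k\pi^{[N]}\cong\oD_k\pi$ for all $k<N$. By \eqref{bz} and
\eqref{twoorbits},
\begin{equation}\label{bracket}
  \pi^{[n+1]}=\ind_{G_n}^{P_{n+1}}(\nu^{-1/2}\pi),\qquad
  \Phi^-\pi^{[n+1]}\cong\pi|_{P_n},\qquad
  \pi^{[N+1]}\cong\Phi^+\pi^{[N]} .
\end{equation}

\subsection{Bilinear forms}

For representations $A,B$ of $P_N$, put $B^*:=\nu^{1/2}B^\vee$ and
\[
  \Bil(A,B):=\Hom_{P_N}(A\otimes B,\nu^{1/2})=\Hom_{P_N}(A,B^*).
\]
For a closed subgroup $H$ of $P_N$, Frobenius reciprocity reads
$\Hom_{P_N}(\ind_H^{P_N}C,R)\cong\Hom_H(C,\delta_H\delta_{P_N}^{-1})$. The
modulus characters $\delta$ of $P_N$, $P_{N-1}V_N$ and $G_{N-1}$ are $\nu$,
$\nu^2$ and $1$. Replacing $\psi$ by $\psi^{-1}$ does not change $\Phi^-$ up to
isomorphism. Hence
\begin{equation}\label{adj}
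  \Bil(A,\Phi^+B)\cong\Bil(\Phi^-A,B),\qquad
  \Bil(A,\sigma^{[m+1]})\cong\Hom_{G_m}(A\otimes\sigma,R),
\end{equation}
where $\sigma$ has degree $m$. The first isomorphism and the definition of
$\Psi^\pm$ give, for $\beta$ of degree $k$,
\begin{equation}\label{layer}
  \Bil(A,\oS_N(\beta))\cong\Hom_{G_k}(\oD_kA,\beta^\dagger).
\end{equation}
These isomorphisms are natural in $A$.

\begin{lem}\label{model}
If $N$ exceeds the degrees of $\pi$ and $\sigma$, then
$\oM(\pi,\sigma)\cong\Bil(\pi^{[N]},\sigma^{[N]})$.
\end{lem}

\begin{proof}
Let the degrees be $n\geq m$. By \eqref{bracket} and \eqref{adj}, we may take
$N=n+1$. If $n=m$, use the second isomorphism of \eqref{adj} and
$\pi^{[n+1]}|_{G_n}\cong\pi\otimes\omega_n$. If $n>m$, then
$\sigma^{[n+1]}\cong(\Phi^+)^{n-m}\sigma^{[m+1]}$, and the space in question is
\[
  \Hom_{G_m}\bigl((\Phi^-)^{n-m-1}(\pi|_{P_n})\otimes\sigma,R\bigr)
  =\oM(\pi,\sigma).\qedhere
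\]
\end{proof}

Filtering $\sigma^{[N]}$ and using \eqref{layer}, we obtain
\begin{equation}\label{bound}
  \mu(\pi,\sigma)\leq\sum_{k\geq0}
  \dim\Hom_{G_k}\bigl(\oD_k\pi,(\oD_k\sigma)^\dagger\bigr).
\end{equation}
In particular, $\mu(\pi,\sigma)$ is finite if $\pi$ and $\sigma$ have finite
length.

\begin{lem}\label{restrict}
Let $0\to A'\to A\to Q\to0$ be an exact sequence of representations of $P_N$,
and assume that $Q$ and $B$ are finite. Let $(\alpha,\beta)$ run over the pairs
of irreducible subquotients of $\oD_kQ$ and $\oD_kB$, for all $k$. The
restriction map $\Bil(A,B)\to\Bil(A',B)$ is
\begin{enumerate}
\item injective, if $\alpha\not\cong\beta^\dagger$ for all these pairs;
\item bijective, if $\alpha$ and $\beta^\dagger$ have different central
characters for all these pairs.
\end{enumerate}
\end{lem}

\begin{proof}
The representation $B^*$ has a finite filtration with quotients
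$C=\oS_N(\beta)^*$. In both cases $\Hom_{P_N}(Q,C)=0$ by \eqref{layer}, which
gives injectivity. In the second case it remains to show that every extension
$0\to C\to E\to Q\to0$ splits. Under \eqref{layer}, the identity of $C$
corresponds to a map $\oD_kC\to\beta^\dagger$. This map extends to $\oD_kE$,
since $\oD_k$ is exact and the hypothesis implies
$\Ext^1_{G_k}(\oD_kQ,\beta^\dagger)=0$. By naturality, the extended map
corresponds to a retraction $E\to C$.
\end{proof}

\subsection{Generic representations}

Call a cuspidal $\rho$ \emph{stable} if $\nu\rho\cong\rho$. Call an irreducible
$\kappa$ \emph{acyclic} if $\supp\kappa$ contains no cycle. The following facts
are part of the classification of Vign\'eras and M\'inguez--S\'echerre
(\cite{V2}, \cite[Sections 6--9]{MS}; see also \cite[Section 2]{KM}).

\begin{itemize}
\item[(G1)] If $\rho$ is cuspidal and not supercuspidal, then $\rho$ is stable
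and $\supp\rho$ is a cycle. The generic subquotient of
$1\times\nu\times\dots\times\nu^{e-1}$ is a stable cuspidal representation of
degree $e$.

\item[(G2)] Let $\rho$ be stable of degree $d$, and let $0\leq a<\ell$. There
is a unique generic irreducible representation $\St(\rho,a)$ with cuspidal
support $a\rho$. Its formation commutes with $\dagger$ and $\theta$. The
Jacquet module $r_{k,ad-k}(\St(\rho,a))$ is
$\St(\rho,j)\otimes\St(\rho,a-j)$ if $k=jd$, and is zero if $d\nmid k$.
\end{itemize}

From now on $\fa,\fb,\fc$ denote finite multisets of stable cuspidal
representations in which all multiplicities are less than $\ell$. For
$\fa=\sum a_\rho\rho$, let $\St(\fa)$ be the product of the
$\St(\rho,a_\rho)$. It is irreducible and generic, by (P3) and the Leibniz
rule.

\begin{itemize}
\item[(G3)] Every generic irreducible representation has the form
$\kappa\times\St(\fa)$, with $\kappa$ generic and acyclic. (In \cite{KM} the two
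factors are called the banal part and the totally non-banal part.)
\end{itemize}

We record three consequences. By (G2), (P3) and the Leibniz rule, the
composition factors of $\bigoplus_k\oD_k\St(\fa)$ are the $\St(\fc)$ with
$\fc\leq\fa$, each occurring once. By (G2), (P3) and Frobenius reciprocity,
\begin{equation}\label{embed}
  \St(\fa)\hookrightarrow\St(\fc)\times\St(\fa-\fc),\qquad\fc\leq\fa.
\end{equation}
Finally, let $\kappa$ be acyclic, not necessarily generic. By (G1), its cuspidal
and supercuspidal supports agree, and they have no stable member. So
$\kappa\times\St(\fa)$ is irreducible, and the non-stable members of its
cuspidal support are exactly the elements of $\supp\kappa$.

\section{Reduction to the basic case}\label{sec:reduction}

The next lemma locates the model of $\pi$ inside the model of $\tau\times\pi$.
It is the counterpart of the open orbit in \cite[Sections 4 and 5]{LS}.

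\begin{lem}\label{open}
Let $N>\deg\tau+\deg\pi$. There is an exact sequence
\[
  0\to\oD_0\tau\otimes\pi^{[N]}\to(\tau\times\pi)^{[N]}\to Q(\tau)\to0
\]
of exact functors of $\tau$, such that $\oD_kQ(\tau)$ has a filtration with
quotients $\oD_i\tau\times\oD_{k-i}\pi$, $i\geq1$.
\end{lem}

\begin{proof}
Put $A:=\tau^{[N-n]}$, where $n=\deg\pi$. Then $(\tau\times\pi)^{[N]}\cong
A\times\pi$ and $\oF_0A\cong\oD_0\tau\otimes\Gamma_{N-n}$. Take
$Q(\tau):=(A/\oF_0A)\times\pi$ and apply the Leibniz rule.
\end{proof}

\begin{proposition}\label{compare}
Let $\tau$ be irreducible, and let $\pi$ and $\sigma$ have finite length.
\begin{enumerate}
\item Assume that for all $i\geq1$, $j\geq0$ and every irreducible subquotient
$\alpha$ of $\oD_i\tau\times\oD_j\pi$, the representation $\alpha^\dagger$ is
not a subquotient of $\oD_{i+j}\sigma$. Then
$\mu(\tau\times\pi,\sigma)\leq\mu(\pi,\sigma)$.
\item Assume that $\tau$ is generic. For all but finitely many unramified
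characters $\chi$ of $F^\times$, restriction is an isomorphism
$\oM(\chi\tau\times\pi,\sigma)\cong\oM(\pi,\sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{restrict} to the sequence of Lemma \ref{open}, with $N$ large
and $B=\sigma^{[N]}$. As $\dim\oD_0\tau\leq1$, this gives (1). In (2), the
scalar matrix $\varpi$ acts on the irreducible subquotients of
$\oD_kQ(\chi\tau)$ by scalars $c\,\chi(\varpi)^i$, where $1\leq i\leq\deg\tau$
and $c$ lies in a finite subset of $R^\times$ independent of $\chi$. So the
hypothesis of Lemma \ref{restrict}(2) excludes only finitely many values of
$\chi(\varpi)$.
\end{proof}

\begin{proposition}\label{symmetry}
If $\pi$ and $\sigma$ are irreducible, then
$\mu(\pi,\sigma)=\mu(\pi^\theta,\sigma^\theta)$.
\end{proposition}

\begin{proof}
Let $\chi$ be an unramified character of $G_1$ outside a suitable finite set.
By (P3), $\chi\times\pi$ is irreducible and
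$(\chi\times\pi)^\theta\cong\pi^\theta\times\chi^{-1}\cong
\chi^{-1}\times\pi^\theta$. By Proposition \ref{compare}(2), neither side of
the asserted equality changes when $\pi$ is replaced by $\chi\times\pi$. The
same applies to $\sigma$. We may thus assume that $\deg\pi=m+1$ and
$\deg\sigma=m$. In this basic case
\[
  \Hom_{G_m}(\pi\otimes\sigma,R)=\Hom_{G_m}(\pi^\theta\otimes\sigma^\theta,R),
\]
since $g\mapsto{}^tg^{-1}$ preserves $G_m\subset G_{m+1}$.
\end{proof}

To apply Proposition \ref{compare}(1), we need to split off a factor $\tau$
whose derivatives of positive degree all retain a prescribed supercuspidal
representation.

\begin{lem}\label{extract}
Let $\pi$ be irreducible and let $x\in\supp\pi$. There are irreducible
representations $\tau$ and $\pi'$, with $\deg\tau\geq1$, such that $\pi$ is a
quotient of $\tau\times\pi'$, and $x\in\supp\alpha$ for every irreducible
subquotient $\alpha$ of every $\oD_i\tau$, $i\geq1$.
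\end{lem}

\begin{proof}
Let $n=\deg\pi$. Choose the least $t$ such that $J:=r_{t,n-t}(\pi^\vee)$ has an
irreducible subquotient whose first factor has $x^\vee$ in its support. Then
$1\leq t\leq n$. As a representation of $G_t$, $J$ is a union of
subrepresentations of finite length, namely the invariants of the open pro-$p$
subgroups of $G_{n-t}$. By (P2), it is canonically the direct sum of two parts,
according as the $G_t$-constituents do or do not have $x^\vee$ in their
support. Both parts are stable under $G_{n-t}$. Hence $J$ has an irreducible
\emph{quotient} $\tau^\vee\otimes\pi'^\vee$ with $x\in\supp\tau$. Frobenius
reciprocity embeds $\pi^\vee$ in $\tau^\vee\times\pi'^\vee$, so $\pi$ is a
quotient of $\tau\times\pi'$.

The assertion on $\oD_i\tau$ is clear for $i\geq t$. Let $0<i<t$, and let
$\alpha$ be an irreducible subquotient of $\oD_i\tau$. Then
$\alpha\otimes\beta$ is a subquotient of $r_{i,t-i}(\tau)$ for some irreducible
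$\beta$. By (P1), $\beta^\vee\otimes\alpha^\vee$ is a subquotient of
$r_{t-i,i}(\tau^\vee)$. By exactness and transitivity of Jacquet functors,
$\beta^\vee$ is the first factor of a subquotient of
$r_{t-i,n-t+i}(\pi^\vee)$. The minimality of $t$ gives $x\notin\supp\beta$.
Since $\supp\tau=\supp\alpha\cup\supp\beta$, we get $x\in\supp\alpha$.
\end{proof}

\begin{lem}\label{gap}
Let $\pi$ and $\sigma$ be irreducible, not both of degree $0$, and without a
common cycle. After possibly replacing $(\pi,\sigma)$ by
$(\pi^\theta,\sigma^\theta)$, and possibly interchanging the two, there is an
$x\in\supp\pi$ with $x^\dagger\notin\supp\sigma$.
\end{lem}

\begin{proof}
Put $X:=\supp\pi$ and $Y:=\supp\sigma$. If the assertion fails, then
$Y=X^\dagger$ and $Y^\theta=(X^\theta)^\dagger$. By \eqref{thetadagger}, the
second equality says that $Y=\nu X^\dagger$. Thus $X$ and $Y=X^\dagger$ are
nonempty and stable under $\nu$, which gives a common cycle.
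\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We use induction on $\deg\pi+\deg\sigma$. If this is $0$, the multiplicity is
$1$. Otherwise, note that the hypothesis is unchanged by $\theta$ and by
interchanging $\pi$ and $\sigma$. So is the multiplicity, by Proposition
\ref{symmetry}. By Lemma \ref{gap}, we may assume that there is an
$x\in\supp\pi$ with $x^\dagger\notin\supp\sigma$.

Take $\tau$ and $\pi'$ as in Lemma \ref{extract}. If $\alpha$ is an irreducible
subquotient of $\oD_i\tau\times\oD_j\pi'$ with $i\geq1$, then
$x^\dagger\in\supp\alpha^\dagger$. By (P1), $\alpha^\dagger$ occurs in no
derivative of $\sigma$. Proposition \ref{compare}(1) now gives
\[
  \mu(\pi,\sigma)\leq\mu(\tau\times\pi',\sigma)\leq\mu(\pi',\sigma).
\]
Since $\supp\pi'\subset\supp\pi$ and $\deg\pi'<\deg\pi$, the last number is at
most $1$.
\end{proof}

For Theorem \ref{C} we also need two lower bounds. They are proved in Sections
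\ref{sec:special} and \ref{sec:forms}.

\begin{proposition}\label{special}
Let $\tau$ be irreducible and generic, and let $\pi$ and $\sigma$ have finite
length. Then $\mu(\tau\times\pi,\sigma)\geq\mu(\pi,\sigma)$.
\end{proposition}

Put
\[
  C(\fa,\fb):=\{\fc\mid\fc\leq\fa,\ \fc^\dagger\leq\fb\}.
\]

\begin{proposition}\label{forms}
One has $\mu(\St(\fa),\St(\fb))\geq|C(\fa,\fb)|$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{C}]
Write $\pi=\kappa\times\St(\fa)$ and $\sigma=\lambda\times\St(\fb)$ as in (G3).
The product in the theorem equals $|C(\fa,\fb)|$. Two applications of
Proposition \ref{special}, followed by Proposition \ref{forms}, give
$\mu(\pi,\sigma)\geq|C(\fa,\fb)|$.

We prove the opposite inequality
\begin{equation}\label{upper}
  \mu(\kappa\times\St(\fa),\lambda\times\St(\fb))\leq|C(\fa,\fb)|
\end{equation}
for all acyclic $\kappa$ and $\lambda$, generic or not, by induction on
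$\deg\kappa+\deg\lambda$. If this is $0$, then \eqref{upper} follows from
\eqref{bound} and the list of composition factors of the derivatives of
$\St(\fa)$ and $\St(\fb)$.

Otherwise, both sides of \eqref{upper} are unchanged by interchanging the two
representations, and by $\theta$. For the right-hand side this follows from
\eqref{thetadagger}, as the members of $\fa$ and $\fb$ are stable. By Lemma
\ref{gap}, we may assume that there is an $x\in\supp\kappa$ with
$x^\dagger\notin\supp\lambda$. Write $\kappa$ as a quotient of
$\tau\times\kappa'$ as in Lemma \ref{extract}.

Let $i\geq1$. By the Leibniz rule, every irreducible subquotient $\alpha$ of
$\oD_i\tau\times\oD_j(\kappa'\times\St(\fa))$ has the form
$\kappa''\times\St(\fc)$, with $x\in\supp\kappa''\subset\supp\kappa$. So the
non-stable representation $x^\dagger$ lies in the cuspidal support of
$\alpha^\dagger$. On the other hand, the irreducible subquotients of the
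derivatives of $\lambda\times\St(\fb)$ have the form
$\lambda''\times\St(\fc')$ with $\supp\lambda''\subset\supp\lambda$, and
$x^\dagger$ does not lie in their cuspidal supports. By Proposition
\ref{compare}(1), the left-hand side of \eqref{upper} is at most
$\mu(\kappa'\times\St(\fa),\lambda\times\St(\fb))$. The induction hypothesis
applies to this pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The prime $\ell$ divides the order of $\GL_m(\FF_q)$ if and only if $e\leq m$.
If $e>m$, then $\supp\sigma$ contains no cycle by \eqref{divide}, and Theorem
\ref{B} applies.

Suppose that $k:=\lfloor m/e\rfloor\geq1$. By (G1), there are pairwise
non-isomorphic stable cuspidal representations $\rho_1,\dots,\rho_k$ of degree
$e$, for example unramified twists of a single one. Multiply
$\rho_1\times\dots\times\rho_k$ and
$\rho_1^\dagger\times\dots\times\rho_k^\dagger$ by characters in general
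position, so as to reach the degrees $n$ and $m$. By (P3), we obtain generic
irreducible representations $\pi$ and $\sigma$. Theorem \ref{C} gives
$\mu(\pi,\sigma)=2^k>1$.
\end{proof}

No generic pair has a larger multiplicity. Indeed, stable cuspidal
representations have degree at least $e$ by \eqref{divide}. So the minima in
Theorem \ref{C} add up to at most $k$, and $1+c\leq2^c$ for every integer
$c\geq0$.

\section{Proof of Proposition \ref{special}}\label{sec:special}

In \cite{LS} the open orbit integral converges when the twist is sufficiently
positive. Here we let the twist be an indeterminate, bound the denominators,
and specialize.

Put $\Lambda:=R[T,T^{-1}]$. Let $\tau_T$ be the space $\tau\otimes\Lambda$ with
the action $g\mapsto T^{\val\det g}\tau(g)$. For $z\in R^\times$, its quotient
$\tau_z$ by $T-z$ is an unramified twist of $\tau$, and $\tau_1=\tau$. Take $N$
large, and consider the spaces of coinvariants
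\[
  K_0:=\bigl(\nu^{-1/2}\pi^{[N]}\otimes\sigma^{[N]}\bigr)_{P_N},\qquad
  K:=\bigl(\nu^{-1/2}(\tau_T\times\pi)^{[N]}\otimes\sigma^{[N]}\bigr)_{P_N}.
\]
By Lemma \ref{model}, $K_0$ has the finite dimension $d:=\mu(\pi,\sigma)$. The
space $K$ is a $\Lambda$-module, and the dual of $K/(T-z)K$ is
$\oM(\tau_z\times\pi,\sigma)$. Since $\oD_0\tau_T\cong\Lambda$, Lemma
\ref{open} gives a $\Lambda$-linear map
\[
  \iota\colon\Lambda\otimes K_0\to K .
\]

By Proposition \ref{compare}(2), $\iota$ is bijective modulo $T-z$ for
infinitely many $z$. An element of its kernel therefore vanishes at infinitely
many points. Hence $\iota$ is injective.

The dual of the cokernel of $\iota$ is $\Bil(Q(\tau_T),\sigma^{[N]})$. By
\eqref{layer} and Lemma \ref{open}, this $\Lambda$-module has a finite
filtration whose quotients embed in modules
\[
  \Hom_{G_k}(\tau'_T\times\pi',\beta^\dagger),
\]
where $\tau',\pi',\beta$ are irreducible and $i:=\deg\tau'\geq1$. The action of
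the scalar matrix $\varpi$ shows that such a module is killed by $T^i-c$ for
some $c\in R^\times$. So there is a nonzero $f\in\Lambda$ which kills the
cokernel of $\iota$, that is,
\[
  f\,\iota(\Lambda\otimes K_0)\subset fK\subset\iota(\Lambda\otimes K_0).
\]
As $\Lambda$ is a principal ideal domain, $fK$ is free of rank $d$. It is a
quotient of $K$. Thus $\dim K/(T-1)K\geq d$, which proves Proposition
\ref{special}.

\section{Proof of Proposition \ref{forms}}\label{sec:forms}

We first arrange that the degrees are equal. Let $\rho_0$ be a stable cuspidal
representation of degree $e$. Adding a general unramified twist of $\rho_0$ to
$\fa$ or to $\fb$ does not change $C(\fa,\fb)$. It does not change the
multiplicity either, by Proposition \ref{compare}(2). All degrees involved are
multiples of $e$, by \eqref{divide}. So we may assume that
\[
  \Pi:=\St(\fa)\quad\text{and}\quad\Sigma:=\St(\fb)
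\]
have the same degree $N\geq1$, and that $\Pi$ and $\Sigma^\dagger$ have
different central characters. Apply Lemma \ref{restrict}(2) to
\[
  0\to\Phi^+(\Pi|_{P_N})\to\Pi^{[N+1]}\to\Psi^+\Pi\to0
\]
and $B=\Sigma^{[N+1]}$. Together with \eqref{bracket} and \eqref{adj}, this
gives
\[
  \oM(\Pi,\Sigma)\cong\Bil(\Pi|_{P_N},\Sigma|_{P_N})
  =\Hom_{P_N}\bigl(\Pi,(\Sigma|_{P_N})^*\bigr).
\]
We shall attach an element of this space to each $\fc\in C(\fa,\fb)$.

\begin{lem}\label{bottom}
Let $\St(\fa')$ and $\St(\fb')$ have the same degree $d\geq1$, and let $A$ and
$B$ be their restrictions to $P_d$. Some element of $\Bil(A,B)$ is nonzero on
$\oF_0A\otimes\oF_0B$.
\end{lem}

\begin{proof}
Let $U$ be the upper unitriangular subgroup of $G_d$. Realize the two
representations in their Whittaker models for $\psi$ and $\psi^{-1}$. For
Whittaker functions $W,W'$ and $\phi\in C_c^\infty(F^d)$, consider the formal
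Laurent series
\[
  \int_{U\backslash G_d}W(g)W'(g)\,\phi\bigl((0,\dots,0,1)g\bigr)\,
  T^{\val\det g}\,dg .
\]
Kurinczuk and Matringe \cite[Sections 3 and 4]{KM} prove that these series span
a fractional ideal of $R[T,T^{-1}]$, and that its generator, the $L$-factor, is
the $L$-factor of the banal parts of the two generic representations. Here the
banal parts have degree $0$. So all these series are Laurent polynomials.

Take for $\phi$ the characteristic function of a small neighbourhood of
$(0,\dots,0,1)$. It follows that
\[
  \int_{U\backslash P_d}W(y)W'(y)\,\nu(y)^{-1}\,T^{\val\det y}\,dy
\]
is a Laurent polynomial, where $dy$ is right invariant. Its value at
$T=q^{-1/2}$ defines an element of $\Bil(A,B)$. The restrictions to $P_d$ of
the functions in $\oF_0A$ and $\oF_0B$ form the spaces $\ind_U^{P_d}\psi$ and
$\ind_U^{P_d}\psi^{-1}$. Two such functions supported on $UK_1$ and equal to $1$
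on $K_1$, for a small open pro-$p$ subgroup $K_1$ of $P_d$, give a nonzero
value.
\end{proof}

\begin{lem}\label{leading}
Let $\fc\in C(\fa,\fb)$, and put $\alpha:=\St(\fc)$ and $c:=\deg\alpha$. Then
$c<N$, and there is a $P_N$-map $b_\fc\colon\Pi\to(\Sigma|_{P_N})^*$ such that
\[
  b_\fc(\oF_{c-1}\Pi)=0\qquad\text{and}\qquad
  b_\fc(\oF_c\Pi)\cong\oS_N(\alpha).
\]
\end{lem}

\begin{proof}
If $c=N$, then $\Pi\cong\alpha\cong\Sigma^\dagger$, which has been excluded.
Put $d:=N-c$. Let $A$ and $B$ be the restrictions to $P_d$ of $\St(\fa-\fc)$
and $\St(\fb-\fc^\dagger)$. The embeddings \eqref{embed}, followed by
restriction of functions from $G_N$ to $P_N$, give $P_N$-maps
\[
  \varphi\colon\Pi\to\alpha\times A,\qquad
  \varphi'\colon\Sigma\to\alpha^\dagger\times B .
\]
Since $\oD_k(\alpha\times A)\cong\alpha\times\oD_{k-c}A$, we have
\[
  \oF_{c-1}(\alpha\times A)=0,\qquad
  \oF_c(\alpha\times A)=\alpha\times\oF_0A\cong\oS_N(\alpha).
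\]
In particular $\varphi(\oF_{c-1}\Pi)=0$.

Evaluation at $1$ is a nonzero map $\Pi\to\alpha\otimes\St(\fa-\fc)$. It is
surjective, because its image is stable under $G_c\times G_d$. Composing it with
the Whittaker functional of $\St(\fa-\fc)$, we get a nonzero linear map
$\Pi\to\alpha$ which factors through $\oD_c\varphi$. Hence $\oD_c\varphi\neq0$.
As $\oS_N(\alpha)$ is irreducible, $\varphi(\oF_c\Pi)=\alpha\times\oF_0A$. In
the same way, $\varphi'(\oF_c\Sigma)=\alpha^\dagger\times\oF_0B$.

Now combine the form of Lemma \ref{bottom} with the canonical pairing of
$\alpha$ and $\alpha^\dagger$, and denote the result by $\langle\,,\,\rangle$.
Let $H\subset P_N$ be the inducing subgroup in \eqref{closed}. For
$f\in\alpha\times A$ and $f'\in\alpha^\dagger\times B$, the function
$\nu^{-1/2}\langle f,f'\rangle$ on $P_N$ transforms on the left under $H$ by
\[
  \nu(h)^{d-1}\nu(y)^{-c},\qquad h\in G_c,\ y\in P_d .
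\]
This is the character $\delta_H\delta_{P_N}^{-1}$. Integration over
$H\backslash P_N$ therefore defines an element of
$\Bil(\alpha\times A,\alpha^\dagger\times B)$. Taking $f$ and $f'$ supported on
$HK_1$, for a small open pro-$p$ subgroup $K_1$ of $P_N$, we see that it is
nonzero on $(\alpha\times\oF_0A)\otimes(\alpha^\dagger\times\oF_0B)$. Its
pullback by $\varphi\otimes\varphi'$ is the required $b_\fc$.
\end{proof}

Suppose that the $b_\fc$ satisfy a nontrivial linear relation. Let $c$ be the
least degree of $\St(\fc)$ among the terms which occur, and restrict the
relation to $\oF_c\Pi$. The terms of larger degree vanish there. The remaining
terms have pairwise non-isomorphic irreducible images, so the sum of these
images is direct. This is a contradiction. Hence the $b_\fc$ are linearly
independent, and Proposition \ref{forms} follows.

\section{Proof of Theorem \ref{D}}

Assume that $\ell$ divides $q-1$. Let $Z\subset F^\times$ be the group of
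$\ell$-th roots of unity, which has order $\ell$. We let it act on
representations of $G_k$ through scalar matrices.

\begin{lem}\label{trivial}
If $\pi$ is irreducible, then $Z$ acts trivially on every $\oD_k\pi$.
\end{lem}

\begin{proof}
Embed $\pi$ in a product $\rho_1\times\dots\times\rho_s$ of cuspidal
representations. Twist $\rho_i$ by $T_i^{\val\det}$, and let $\mathcal I$ be the
resulting product over $\Lambda:=R[T_1^{\pm1},\dots,T_s^{\pm1}]$. As $\oD_k$ is
exact, it suffices to treat $\oD_k\mathcal I$.

By the Leibniz rule, $\oD_k\mathcal I$ has a filtration whose quotients are
torsion-free over $\Lambda$, and are indexed by the subsets
$I\subset\{1,\dots,s\}$ with $\sum_{i\in I}\deg\rho_i=k$. On the quotient
indexed by $I$, the centre of $G_k$ acts by a character. This character is
trivial on $Z$, since $\Lambda$ has no nontrivial $\ell$-th root of unity. Its
value at $\varpi$ is a nonzero constant times $\prod_{i\in I}T_i^{\deg\rho_i}$.
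These values are pairwise distinct. Over the fraction field of $\Lambda$, the
eigenspaces of $\varpi$ therefore split the filtration $Z$-equivariantly. Since
$\oD_k\mathcal I$ is torsion-free, $Z$ acts trivially on it.
\end{proof}

\begin{lem}\label{extend}
Let $A$ and $B$ be representations of $P_N$, $N\geq2$, such that $Z$ acts
trivially on $\Psi^-A$ and $\Psi^-B$. Then every $b\in\Bil(\Phi^+\Phi^-A,B)$
extends to an element of $\Bil(A,B)$.
\end{lem}

\begin{proof}
For a lattice $L$ in $V_N\cong F^{N-1}$, let $\epsilon_L$ be the operator of
averaging over $L$. The subspace $\Phi^+\Phi^-A$ is the kernel of $A\to
A_{V_N}$. It consists of the vectors killed by $\epsilon_L$ for all large $L$.

Fix $u\in A$ and $v\in B$. By hypothesis, $\epsilon_Lu$ and $\epsilon_Lv$ are
fixed by $Z\subset G_{N-1}$ for all large $L$. For such an $L$ and a lattice
$L'\supset L$, write
\[
  \epsilon_L-\epsilon_{L'}=\sum_{\xi\neq1}\epsilon_\xi ,
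\]
where $\xi$ runs over the nontrivial characters of $L'/L$, and $\epsilon_\xi$
is the corresponding projector for $L'$. The number
\[
  b(\epsilon_\xi u,v)=b(\epsilon_\xi\epsilon_Lu,\epsilon_Lv)
\]
depends only on the $Z$-orbit of $\xi$. Every orbit has $\ell$ elements,
because $z-1$ is a unit of the ring of integers for $z\in Z\setminus\{1\}$.
Hence $b((\epsilon_L-\epsilon_{L'})u,v)=0$ in $R$. It follows that
\[
  \tilde b(u,v):=b((1-\epsilon_L)u,v)
\]
is independent of $L$ for large $L$. The form $\tilde b$ is bilinear and extends
$b$. It lies in $\Bil(A,B)$, since conjugation by $P_N$ permutes the lattices.
\end{proof}

Under the hypothesis of Lemma \ref{extend}, we obtain from \eqref{bz},
\eqref{adj} and \eqref{layer} an exact sequence
\[
  0\to\Hom_{G_{N-1}}\bigl(\Psi^-A,(\Psi^-B)^\dagger\bigr)\to\Bil(A,B)
  \to\Bil(\Phi^-A,\Phi^-B)\to0 .
\]
By Lemma \ref{trivial}, this applies to $A=(\Phi^-)^j\pi^{[N]}$ and
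$B=(\Phi^-)^j\sigma^{[N]}$, for $N>n$ and $0\leq j\leq N-2$. Adding dimensions
shows that \eqref{bound} is an equality. This is Theorem \ref{D}.

\end{document}
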